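\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\usepackage{fullpage}
\renewcommand{\div}{\mathop{\mathrm{div}}\nolimits}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\bt{{\mathbf t}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Fractional symmetric systems below the order one half and stable nonlocal minimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider bounded solutions of the fully coupled symmetric system
$$(-\Delta)^{s_i}u_i=H_i(u_1,\dots,u_m)\quad\text{in }\R^n,$$
where $0<s_i<1$ and $s_*=\min_i s_i<1/2$. We prove that $H$-monotone solutions in $\R^3$ are one-dimensional, for a general nonlinearity and arbitrary orders. This is the three-dimensional case left open by Fazly. Under two conditions on the zeros of $H$, which hold for double-well potentials, we reach the same conclusion for stable solutions in $\R^3$ and for $H$-monotone solutions in $\R^4$. In particular, De Giorgi's conjecture for the fractional Allen--Cahn equation holds in $\R^4$ for every $s<1/2$. A main step is that stable nonlocal minimal cones in $\R^3$ are flat for every value of the fractional parameter. This was known only near the two ends of its range.
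\end{abstract}

\noindent{\it\footnotesize 2020 Mathematics Subject Classification.} {\scriptsize 35R11, 35J50, 35B35, 35B53, 49Q05}\\
{\it\footnotesize Keywords: fractional elliptic systems, De Giorgi's conjecture, stable solutions, nonlocal minimal cones.}

\section{Introduction}

This article concerns bounded solutions $u=(u_i)_{i=1}^m$ of
\begin{equation}\label{main}
(-\Delta)^{s_i}u_i=H_i(u)\quad\text{in }\R^n,\qquad 1\le i\le m.
\end{equation}
Here $0<s_i<1$, $s_*=\min_i s_i$, and $H\in C^{1,\gamma}_{loc}(\R^m;\R^m)$ with $\gamma>\max(0,1-2s_*)$. We always assume that the system is symmetric and fully coupled:
\begin{equation}\label{coupled}
H=-\nabla F,\qquad \partial_jH_i\ne0\ \text{ everywhere in }\R^m\ \text{ for }i\ne j.
\end{equation}
The second condition is the standing hypothesis (1.2) of Fazly \cite{faz}, which we take to hold at every point of $\R^m$. For $m=1$, \eqref{coupled} is no restriction.

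The operator $(-\Delta)^{s_i}$ has symbol $|\xi|^{2s_i}$ and kernel $K_i(h)=c_{n,s_i}|h|^{-n-2s_i}$. The Caffarelli--Silvestre extension \cite{cafs} $v_i$ of $u_i$ solves
$$\div(y^{1-2s_i}\nabla v_i)=0\ \text{ in }\R^{n+1}_+,\qquad -\lim_{y\to0}y^{1-2s_i}\partial_yv_i=d_iH_i(u)\ \text{ on }\partial\R^{n+1}_+,$$
with a constant $d_i>0$. We write $a_{ij}(x)=\partial_jH_i(u(x))$ and
$$Q(\xi)=\sum_i\frac12\iint K_i(x-z)(\xi_i(x)-\xi_i(z))^2\,dx\,dz-\sum_{i,j}\int a_{ij}\xi_i\xi_j\,dx.$$

\begin{dfn}
The system is orientable if, after some of the unknowns are replaced by their negatives, $\partial_jH_i>0$ for $i\ne j$. We make this replacement once and for all. A solution of an orientable system is
\begin{itemize}
\item stable, if $Q(\xi)\ge0$ for all $\xi\in C_c^\infty(\R^n;\R^m)$;
\item $H$-monotone, if $\partial_nu_i>0$ for all $i$;
\item one-dimensional, if $u_i(x)=u_i^*(\Gamma\cdot x)$ for all $i$, with a common unit vector $\Gamma$ and nondecreasing functions $u_i^*$.
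\end{itemize}
A point $\bt\in\R^m$ is a stable zero if $H(\bt)=0$ and $D^2F(\bt)\ge0$.
\end{dfn}

A positive solution of the linearized system gives $Q\ge0$, see \cite[Lemma 3.1]{faz}. So $H$-monotone solutions, and the stable solutions of \cite{faz}, are stable in our sense.

De Giorgi conjectured that bounded monotone solutions of $-\Delta u=u-u^3$ are one-dimensional for $n\le8$. The classical results are in \cite{gg,ac,sav,dkw}. Stable solutions in $\R^3$ were recently classified in \cite{llw,cffs}, and a proof of the whole conjecture is announced in \cite{oai}. For $(-\Delta)^su=H(u)$ with a general $H$, symmetry is known for stable solutions in $\R^2$ \cite{cso,cs2,sv} and for monotone solutions in $\R^3$ when $s\ge1/2$ \cite{cc1,cc2}. For $s=1/2$, Figalli and Serra \cite{fse} treated stable solutions in $\R^3$ and monotone solutions in $\R^4$.

For $s<1/2$ and $n\ge3$, the available results concern nonlinearities of Allen--Cahn type and rest on the improvement of flatness of Dipierro, Serra and Valdinoci \cite{dsv}. Monotone solutions in $\R^3$ are one-dimensional \cite{dfv,dsv}. Cabr\'e, Cinti and Serra \cite{ccs2} reduced the study of stable solutions to that of stable nonlocal minimal cones of order $2s$. In $\R^3$, such cones were known to be flat for $2s$ close to $1$ \cite{ccs1} and, by work of Tsiamis \cite{ts}, for $2s$ close to $0$. For $\R^4$ and $2s$ close to $1$, see \cite{cdsv}.

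Systems were studied in \cite{fg,dp,fs}. The main theorem of \cite[Theorem 4.2]{faz} gives symmetry for \eqref{main} when $n=2$ and $u$ is stable, and when $n=3$, $s_*\ge1/2$ and $u$ is $H$-monotone. That paper lists two open cases: $n=3$ with $s_*<1/2$, and $n\ge4$.

Our results are as follows. In the first two, $s_*<1/2$ and the other orders are arbitrary in $[s_*,1)$.
\begin{enumerate}
\item Bounded $H$-monotone solutions in $\R^3$ are one-dimensional, with no further condition on $H$ (Theorem \ref{thA}). Together with \cite{faz}, this covers all orders in dimension three.
\item Bounded stable solutions in $\R^3$ and bounded $H$-monotone solutions in $\R^4$ are one-dimensional (Theorem \ref{thB}), provided that
\begin{enumerate}
\item[(A1)] every stable zero is a local minimum of $F$, or $s_*>3/10$; and
\item[(A2)] only one index $i$ has $s_i=s_*$, or no level set of $F$ contains three stable zeros.
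\end{enumerate}
\item Stable $\alpha$-minimal cones in $\R^3$ are flat for every $\alpha\in(0,1)$ (Theorem \ref{thC}). Hence minimizers of the fractional perimeter are smooth in $\R^3$.
\end{enumerate}
Condition (A1) holds whenever $F$ is a Morse function, and (A2) is automatic for $m=1$. We do not know whether they can be removed. We do not treat couplings that vanish somewhere, the case $n=4$ with $s_*\ge1/2$, or dimensions $n\ge5$.

Section \ref{s2} contains standard estimates and a lemma by which a component of lowest order controls all the others. Section \ref{s3} is devoted to a Poincar\'e type inequality, energy estimates and a monotonicity formula. In Section \ref{s4} we show that one monotone blow-down forces symmetry, and we classify homogeneous blow-downs in $\R^3$. The symmetry theorems are proved in Section \ref{s5}. Section \ref{s6} deals with Allen--Cahn nonlinearities and minimal cones.

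\section{Standard Estimates and a Comparison Lemma}\label{s2}

\begin{notation}
In Sections \ref{s2}--\ref{s4}, $u$ is a bounded stable solution and $s_1=s_*<1/2$. We set
$$\alpha=2s_*,\qquad I=\{j:s_j=s_*\},\qquad \rho(x)=(1+|x|^2)^{-(n+\alpha)/2},\qquad w^\pm=\max(\pm w,0).$$
Kernels are evaluated at $x-z$. Constants may depend on $u$, but not on the centers or radii of balls.
\end{notation}

By the Schauder estimates of \cite{sil,cs1}, $u_j$ has finite $C^{1+2s_j+\eps}(\R^n)$ norm for some $\eps>0$, and $(-\Delta)^{s_j}\nabla u_j=\sum_la_{jl}\nabla u_l$. Every sequence of translates of $u$ subconverges in $C^1_{loc}$ to a bounded stable solution. By \eqref{coupled}, $a_{jl}\ge c>0$ for $j\ne l$.

Let $\Phi:\R^n\to[0,\infty)$ be convex and positively $1$-homogeneous. Choose a Borel subgradient $\zeta_j(x)\in\partial\Phi(\nabla u_j(x))$, and set
$$g_j=\Phi(\nabla u_j),\qquad \Xi_j(x,z)=g_j(z)-\zeta_j(x)\cdot\nabla u_j(z)\ge0.$$
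Write $L_j^tw(x)=\int_{|x-z|>t}K_j\,(w(x)-w(z))\,dz$. We have $\zeta_j\cdot\nabla u_l\le g_l$, with equality for $l=j$. This gives a Kato inequality: uniformly in $x$, as $t\to0$,
\begin{equation}\label{kato}
L^t_jg_j(x)+\int_{|x-z|>t}K_j\,\Xi_j(x,z)\,dz=\zeta_j(x)\cdot L_j^t\nabla u_j(x)\le\sum_la_{jl}(x)g_l(x)+o(1).
\end{equation}
In particular $g$ is a subsolution, by which we mean that $(-\Delta)^{s_j}g_j\le\sum_la_{jl}g_l$ in distributions for all $j$.

\begin{lemma}\label{comp}
Let $R\ge1$, $0\le\omega\in C_c^\infty(B_4)$ and $\omega_R=\omega(\cdot/R)$. Let $g=(g_j)$ be any bounded nonnegative function on $\R^n$ that is a subsolution near the support of $\omega_R$. Then
\begin{equation}\label{comp1}
\sum_j\int\omega_Rg_j\le C\int\omega_Rg_1+C\|\omega\|_{C^2}R^{-\alpha}\sum_j\int\rho(x/R)g_j(x)\,dx.
\end{equation}
The same holds with any other center. Consequently there is $R_0$ such that, for all $\Phi$, all $j$ and all $R\ge R_0$,
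\begin{equation}\label{comp2}
\sup_x\int_{B_R(x)}\Phi(\nabla u_j)\le C\sup_x\int_{B_R(x)}\Phi(\nabla u_1).
\end{equation}
\end{lemma}

\noindent\textbf{Proof:} We may assume $m\ge2$. For $\xi=(\xi_2,\dots,\xi_m)$ let $Q'(\xi)=Q(0,\xi)$. If $\xi\ge0$, put $\varphi=\sum_{j\ge2}\xi_j$. Since $s_1\le s_j$, we have $Q(\varphi,0)\le C(Q'(\xi)+\|\xi\|_2^2)$. Hence, for $t>0$,
$$0\le Q(t\varphi,\xi)\le Q'(\xi)-2ct\|\xi\|_2^2+Ct^2\big(Q'(\xi)+\|\xi\|_2^2\big).$$
Taking $t$ small gives $Q'(\xi)\ge c\|\xi\|_2^2$. This holds for all $\xi$, since taking absolute values of the components does not increase $Q'$.

So there is $\theta^k\ge0$ in $\prod_{j\ge2}H^{s_j}(\R^n)$ with
$$(-\Delta)^{s_j}\theta^k_j-\sum_{l\ge2}a_{jl}\theta^k_l=1_{B_k},\qquad j\ge2.$$
It is bounded, by Young's inequality applied finitely many times, because the kernel of $((-\Delta)^{s_j}+1)^{-1}$ lies in $L^1\cap L^p$ for some $p>1$.

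Let $\zeta^2=\rho((\cdot-x_0)/\ell)$ with $\ell\ge1$. Then $\int K_j(\zeta(x)-\zeta(z))^2dz\le C\ell^{-\alpha}\zeta(x)^2$. Testing with $\zeta^2\theta^k$ gives
$$c\|\zeta\theta^k\|_2^2\le Q'(\zeta\theta^k)\le\sum_{j\ge2}\int\zeta^2\theta^k_j+C\ell^{-\alpha}\|\zeta\theta^k\|_2^2 .$$
Fixing $\ell$ large, we get $\|\theta^k\|_{L^2(B_1(x_0))}\le C$ for all $x_0$ and $k$. Interpolation with the estimate $\|\theta^k\|_{C^\eps}\le C(1+\|\theta^k\|_\infty)$ gives $\|\theta^k\|_\infty\le C$. As $k\to\infty$ we obtain $0\le\theta_j\in C^{2s_j+\eps}(\R^n)$ with $(-\Delta)^{s_j}\theta_j-\sum_{l\ge2}a_{jl}\theta_l=1$.

Now $(-\Delta)^{s_j}(\theta_j\omega_R)=\omega_R(-\Delta)^{s_j}\theta_j+e_j$, where
$$e_j(x)=\theta_j(x)(-\Delta)^{s_j}\omega_R(x)-\int K_j\,(\omega_R(x)-\omega_R(z))(\theta_j(x)-\theta_j(z))\,dz.$$
Since $\alpha\le2s_j$ and $\alpha<1$, we have $|e_j(x)|\le C\|\omega\|_{C^2}R^{-\alpha}\rho(x/R)$. Test the inequality for $g_j$ with $\theta_j\omega_R$ and sum over $j\ge2$. By the symmetry of $(a_{jl})$,
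$$\sum_{j\ge2}\int(\omega_R+e_j)g_j\le\sum_{j\ge2}\int a_{j1}\theta_j\,\omega_Rg_1.$$
This proves \eqref{comp1}. For \eqref{comp2}, take the supremum over centers and absorb the last term of \eqref{comp1}. \hfill$\Box$

\section{A Poincar\'e Type Inequality and Energy Estimates}\label{s3}

\begin{lemma}\label{poin}
For every $\Phi$ as above and every $\eta\in C_c^\infty(\R^n)$,
\begin{equation}\label{P}
\sum_j\iint K_j\,\eta(x)^2g_j(x)\,\Xi_j(x,z)\,dx\,dz\le\frac12\sum_j\iint K_j\,(\eta(x)-\eta(z))^2g_j(x)g_j(z)\,dx\,dz.
\end{equation}
\end{lemma}

\noindent\textbf{Proof:} Multiply \eqref{kato} by $\eta^2g_j$, integrate, sum over $j$, and use the identity
$$(g(x)-g(z))\big((\eta^2g)(x)-(\eta^2g)(z)\big)=\big((\eta g)(x)-(\eta g)(z)\big)^2-(\eta(x)-\eta(z))^2g(x)g(z).$$
As $t\to0$, we find that $Q(\eta g)$ plus the left side of \eqref{P} is at most the right side. Finally, $Q(\eta g)\ge0$. \hfill$\Box$

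\medskip
For balls with an arbitrary common center, and with $r$ the distance to that center, we set
$$D_j(R)=\frac1{2d_j}\int_{B_R^+}y^{1-2s_j}|\nabla v_j|^2,\qquad N(R)=\sum_j\frac1{d_j}\int_{\partial B_R^+\cap\{y>0\}}y^{1-2s_j}(\partial_rv_j)^2,\qquad P(R)=\int_{B_R}F(u),$$
and $D=\sum_jD_j$. We also set $M(R)=\sup_xR^{1-n}\int_{B_R(x)}|\nabla u|$.

\begin{lemma}\label{bv}
The following hold.
\begin{enumerate}
\item[(i)] $D(R)\le C(\Lambda R)^{1-\alpha}\int_{B_{2\Lambda R}}|\nabla u|+C\Lambda^{-\alpha}R^{n-\alpha}$ for $R,\Lambda\ge1$.
\item[(ii)] For all $j$,
$$\iint_{B_R\times B_R}K_j\big(|\nabla u_j(x)||\nabla u_j(z)|-\nabla u_j(x)\cdot\nabla u_j(z)\big)\,dx\,dz\le CR^{-2}D(2R).$$
\item[(iii)] For $R\ge R_0$, $M(R)^2\le CR^{\alpha-n}\sup D(2R)$, the supremum being over all centers.
\item[(iv)] $M(R)\le C$ for $R>0$, and $D(R)\le CR^{n-\alpha}$ for $R\ge1$.
\item[(v)] If $D(R)=o(R^2)$, then $u$ is one-dimensional. In particular this holds when $n\le2$.
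\end{enumerate}
\end{lemma}

\noindent\textbf{Proof:} (i) Let $\omega_j(h)=\|u_j(\cdot+h)-u_j\|_{L^2(B_R)}$. The gradient of the Poisson kernel has zero mean in $h$ and is bounded by $Cy^{2s_j-1}(|h|+y)^{-n-2s_j}$. Therefore
$$y^{1-s_j}\|\nabla v_j(\cdot,y)\|_{L^2(B_R)}\le C\int\min\Big(\frac y{|h|},\frac{|h|}y\Big)^{s_j}\frac{\omega_j(h)}{|h|^{s_j}}\,\frac{dh}{|h|^n}.$$
Schur's test gives
\begin{equation}\label{gag}
D_j(R)\le C\int K_j(h)\,\omega_j(h)^2\,dh.
\end{equation}
As $u$ and $\nabla u$ are bounded,
\begin{equation}\label{incr}
\omega_j(h)^2\le C\min(|h|,|h|^2)\int_{B_{R+|h|}}|\nabla u|.
\end{equation}
Use \eqref{incr} for $|h|\le\Lambda R$, and $\omega_j^2\le CR^n$ otherwise.

(ii) Let $\bar\eta$ be a standard cutoff between $B_R^+$ and $B_{2R}^+$, with trace $\eta$. Let $\xi_j=\eta|\nabla u_j|$. Since $a_{ij}\ge0$ for $i\ne j$ and $Q(\xi)\ge0$,
$$\sum_j\iint K_j\,\eta(x)\eta(z)\big(|\nabla u_j(x)||\nabla u_j(z)|-\nabla u_j(x)\cdot\nabla u_j(z)\big)\le\sum_{l=1}^nQ(\eta\partial_lu)-Q(\xi)\le\sum_{l=1}^nQ(\eta\partial_lu).$$
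Extend $\eta\partial_lu_j$ by $\bar\eta\partial_lv_j$ and use the linearized equation. The last sum is then at most
$$\sum_jd_j^{-1}\int y^{1-2s_j}|\nabla_xv_j|^2|\nabla\bar\eta|^2\le CR^{-2}D(2R).$$

(iii) The term $j=1$ of the last computation gives
$$\Big(\int\eta|\nabla u_1|\Big)^2\le\Big|\int\eta\nabla u_1\Big|^2+CR^{n+\alpha-2}D(2R).$$
Moreover $\int\eta\,\partial_lu_1=\int_{\R^{n+1}_+}(\partial_l\bar\eta\,\partial_yv_1-\partial_y\bar\eta\,\partial_lv_1)$. By Cauchy--Schwarz, the square of this is at most $CR^{n+\alpha-2}D(2R)$. Now apply \eqref{comp2} with $\Phi(p)=|p|$.

(iv) By (iii), and (i) with $\Lambda=1$, we have $M(R)^2\le C(1+M(R))$ for $R\ge R_0$. Also $M(R)\le CR$. So $M$ is bounded, and (i) gives the bound for $D$.

(v) By (ii), $\nabla u_1=|\nabla u_1|\Gamma$ for a fixed unit vector $\Gamma$. Apply \eqref{comp2} with $\Phi(p)=(e\cdot p)^-$. It gives $\partial_eu_j\ge0$ for all $j$ whenever $e\cdot\Gamma\ge0$. \hfill$\Box$

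\medskip
The idea of deriving a $BV$ bound from stability is due to Cinti, Serra and Valdinoci \cite{csv}, building on \cite{sva}. For $m=1$, part (iv) is in \cite{ccs2,gl}. Next we show that the components of higher order carry little energy. Fix $0<\delta\le(1-\alpha)/4$ with $\delta\le2s_j-\alpha$ for all $j\notin I$. We say that $(M_\beta)$ holds if $M(r)\le Cr^{-\beta}$ for all $r>0$. By Lemma \ref{bv}, $(M_0)$ holds.

\begin{lemma}\label{small}
If $(M_\beta)$ holds with $0\le\beta\le(1-\alpha)/2$, then for $R\ge1$
$$\int_{B_R}|\nabla u|+\sum_{j\notin I}D_j(R)\le CR^{n-\alpha-2\beta-\delta}.$$
\end{lemma}

\noindent\textbf{Proof:} The first term is at most $CR^{n-1-\beta}$, and $\alpha+\beta+\delta<1$. By \eqref{incr}, the region $|h|\le1$ in \eqref{gag} obeys the same bound.

Let $A_r(x)=r^{1-n}\int_{B_r(x)}|\nabla u|$. On any ball $B$ of radius $R$,
$$\int_BA_r^2\le Cr^{-\beta}\int_BA_r\le CR^{n-2\beta}\min(1,r/R)^{1-\beta}.$$
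By Poincar\'e's inequality, $|u(x+h)-u(x)|\le C\sum_r(A_r(x)+A_r(x+h))$, where the sum is over $r=2^{1-l}|h|$, $l\ge0$. Thus
$$\omega_j(h)^2\le CR^{n-2\beta}(|h|/R)^{1-\beta}\ \text{ for }|h|\le R,\qquad \omega_j(h)^2\le CR^{n-2\beta}\log^2(2|h|/R)\ \text{ for }|h|\ge R.$$
For $j\notin I$ and $|h|\ge1$ we have $K_j(h)\le C|h|^{-n-\alpha-\delta}$. Insert these bounds in \eqref{gag}. \hfill$\Box$

\medskip
Multiplying the extended equations by $r\partial_rv_j$ gives the Pohozaev identity (see \cite{cc2} and the proof of \cite[Theorem 3.4]{faz})
\begin{equation}\label{poh}
R\,(D+P)'=RN+\sum_j(n-2s_j)D_j+nP.
\end{equation}
Hence $(R^{-n}(D+P))'=R^{-n}N-R^{-n-1}\sum_j2s_jD_j$. Since $\int_R^{2R}N\le2D(2R)\le CR^{n-\alpha}$, the averages of $F(u)$ over $B_R$ converge at rate $R^{-\alpha}$, uniformly in the center. The limit does not depend on the center, because $F(u)$ is bounded. We subtract it from $F$. From now on,
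\begin{equation}\label{norm}
|P(R)|\le CR^{n-\alpha}\quad\text{for }R\ge1.
\end{equation}

Let $\mathcal Z$ be the set of constant functions that are limits of translates of $u$. Each $\bt\in\mathcal Z$ is a stable zero, and $F(\bt)=0$ by \eqref{norm}. Let $V\supset\mathcal Z$ be open. By compactness of translates, there is $C$ such that $u(x)\notin V$ implies $\int_{B_C(x)}|\nabla u|\ge1/C$. So
\begin{equation}\label{V}
|\{x\in B_R:u(x)\notin V\}|\le C\int_{B_{R+C}}|\nabla u|.
\end{equation}
If every stable zero is a local minimum of $F$, we may take for $V$ the interior of $\{F\ge0\}$. Then
\begin{equation}\label{sign}
P(R)\ge-C\int_{B_{R+C}}|\nabla u|\quad\text{for all centers and all }R\ge1.
\end{equation}

\begin{thm}\label{mono}
Assume that \eqref{sign} holds, or that $n<10s_*$. Then $\int_1^\infty r^{\alpha-n}N(r)\,dr<\infty$, and one of the following holds:
\begin{enumerate}
\item[(a)] $\limsup_{R\to\infty}R^{1-n}\int_{B_R}|\nabla u|>0$;
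\item[(b)] $D(R)=o(R^{n-1})$, and $(M_\beta)$ holds with $\beta=(1-\alpha)/2$.
\end{enumerate}
\end{thm}

\noindent\textbf{Proof:} Put $b=n-\alpha$. Suppose that $(M_\beta)$ holds with $0\le\beta\le(1-\alpha)/2$. We claim that, for all centers and all $R\ge1$,
\begin{equation}\label{claim}
R^{-b}D(R)+\int_R^\infty r^{-b}N(r)\,dr\le C\limsup_{L\to\infty}L^{-b}D(L)+CR^{-2\beta-\delta}.
\end{equation}

First assume \eqref{sign}. The function $W=R^{-b}(D+P)$ is bounded for $R\ge1$. By \eqref{poh},
$$W'=R^{-b}N+R^{-b-1}\Big(\alpha P-\sum_{j\notin I}(2s_j-\alpha)D_j\Big).$$
Lemma \ref{small} and \eqref{sign} give
$$R^{-b}D(R)+\int_R^Lr^{-b}N\,dr+\alpha\int_R^Lr^{-b-1}P^+dr\le W(L)+CR^{-2\beta-\delta}.$$
In particular $L^{-b}P^+(L)\to0$ along some sequence $L\to\infty$, and \eqref{claim} follows.

Now assume $n<10s_*$, that is, $b<4\alpha$. The function $w_j=r\partial_rv_j$ solves $\div(y^{1-2s_j}\nabla w_j)=0$, with
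$$-d_j^{-1}\lim_{y\to0}y^{1-2s_j}\partial_yw_j=\sum_la_{jl}w_l+2s_jH_j(u).$$
Let $\eta=\eta(r)$ be Lipschitz with compact support. Stability, tested with the trace of $\eta w$, gives
$$0\le\sum_jd_j^{-1}\int y^{1-2s_j}\big(w_j^2\eta'^2+2s_j\nabla v_j\cdot\nabla(\eta^2w_j)\big).$$
Use $\nabla v_j\cdot\nabla w_j=|\nabla v_j|^2+\frac12r\partial_r|\nabla v_j|^2$ and integrate by parts. The result is
$$\sum_jd_j^{-1}\int y^{1-2s_j}\Big\{s_j\big[(n-2s_j)\eta^2+2r\eta\eta'\big]|\nabla v_j|^2-\big[4s_jr\eta\eta'+r^2\eta'^2\big](\partial_rv_j)^2\Big\}\le0.$$
Take $\eta=\max(r,R)^{-b/2}$, cut off between $r=L$ and $r=2L$. For $j\in I$, the braces equal $s_*bR^{-b}|\nabla v_j|^2$ when $r<R$, and $b(\alpha-b/4)r^{-b}(\partial_rv_j)^2$ when $R<r<L$. The region $L<r<2L$ contributes $O(L^{-b}D(2L))$. The indices $j\notin I$ contribute $O(R^{-2\beta-\delta})$, by Lemma \ref{small} on dyadic annuli. This proves \eqref{claim}.

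The case $\beta=0$ of \eqref{claim} gives the integrability of $r^{-b}N$. Suppose that (a) fails. By Lemma \ref{bv}(i) with $\Lambda$ arbitrarily large, $L^{-b}D(L)\to0$ for every center. So $(M_\beta)$ implies $D(R)\le CR^{b-2\beta-\delta}$, uniformly in the center. By Lemma \ref{bv}(iii), this implies $(M_{\beta+\delta/2})$. After finitely many steps we may take $\beta=(1-\alpha)/2$, and then $D(R)\le CR^{n-1-\delta}$. \hfill$\Box$

\medskip
The test function in the second case is adapted from \cite{cfrs,csp}. For monotone solutions, \eqref{sign} comes from a sliding argument in the spirit of \cite{bcn}.

\begin{lemma}\label{slide}
Let $u$ be $H$-monotone, and suppose that its limits $u^{\pm\infty}$ as $x_n\to\pm\infty$ are one-dimensional. Then $\bt^-=(\inf u_j)_j$ and $\bt^+=(\sup u_j)_j$ are distinct points of $\mathcal Z$, and $F(u)\ge0$.
\end{lemma}

\noindent\textbf{Proof:} The components of $u^{+\infty}$ are nondecreasing in a common direction, so $\bt^+\in\mathcal Z$. Likewise $\bt^-\in\mathcal Z$. Also $t_j^-<u_j<t_j^+$.

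Suppose that $F$ is negative somewhere in the box $\prod_j[t_j^-,t_j^+]$. Minimize
$$\frac14\sum_j\iint K_j(w_j(x)-w_j(z))^2\,dx\,dz+\int_{B_R}F(w)$$
among maps $w$ with values in the box and with $w=\bt^-$ outside $B_R$. For large $R$ the minimum is negative, since the first term is $O(R^{n-\alpha})$ on dilates of a fixed smooth competitor. So the minimizer $w$ is not identically $\bt^-$.

By cooperativity, $H_j\ge0$ on the face $t_j=t_j^-$ of the box, and $H_j\le0$ on the face $t_j=t_j^+$. Freeze the other components and continue $H_j$ as a constant in $t_j$ beyond these faces. Truncation then shows that $w_j$ is an unconstrained minimizer. So $w$ solves \eqref{main} in $B_R$. It is a classical solution there, and it is continuous in $\R^n$ by \cite{ros}. At a point where $w_j=t_j^+$ we would have $(-\Delta)^{s_j}w_j>0\ge H_j(w)$. Hence $\max w_j<t_j^+$.

Since $\bt^+\in\mathcal Z$, the set of $x_0$ with $w(\cdot-x_0)<u$ in every component is nonempty. It is open. It is also closed. Indeed, a contact point of the $j$th components must lie in $B_R(x_0)$. There $(-\Delta)^{s_j}(u_j-w_j(\cdot-x_0))<0$, while $H_j(u)\ge H_j(w(\cdot-x_0))$. So the set is all of $\R^n$, and $t_j^-\ge\max w_j$ for all $j$. This is a contradiction. \hfill$\Box$

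\section{Blow-Down Limits and Homogeneous Solutions}\label{s4}

Let $R_k\to\infty$, $\eps=\eps_k=1/R_k$ and $u^k=u(R_k\,\cdot)$. By Lemma \ref{bv}(iv), a subsequence converges in $L^1_{loc}$ to some $U\in BV_{loc}$, which we call a blow-down. Write $DU_j=\nu_j\mu_j$ with $\mu_j=|DU_j|$. Then $\mu_j(B_r(x))\le Cr^{n-1}$.

After rescaling, \eqref{P} holds for $u^k$ with $K_j$ replaced by $\eps^{2s_j-\alpha}K_j$. This kernel is at most $C|h|^{-n-\alpha}$ for $|h|\ge\eps$. Since $M\le C$ and $|\nabla u^k|\le C/\eps$, we get
\begin{equation}\label{ui}
\eps^{2s_j-\alpha}\int_{|x-z|<r}|x-z|^2K_j\,|\nabla u_j^k(z)|\,dz\le Cr^{1-\alpha}\quad\text{for }r\ge\eps.
\end{equation}

\begin{lemma}\label{blow}
\begin{enumerate}
\item[(i)] For $j\in I$, $|\nabla u_j^k|\rightharpoonup\mu_j$. For every $j$, every $\Phi$ and every $0\le\omega\in C_c^\infty(\R^n)$,
$$\limsup_k\int\omega\,\Phi(\nabla u^k_j)\le C\int\omega\,\Phi(\nu_1)\,d\mu_1.$$
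In particular, for $j\in I$ we have $\mu_j\le C\mu_1$, and $\nu_j=\nu_1=:\nu$ holds $\mu_j$-a.e.
\item[(ii)] Let $|e|\le1$, $g=1-e\cdot\nu$ and $\Xi(x,z)=1-\nu(x)\cdot\nu(z)$. For $\eta\in C_c^\infty(\R^n)$,
\begin{equation}\label{lim}
\sum_{j\in I}\iint\frac{\eta(x)^2g(x)\,\Xi(x,z)}{|x-z|^{n+\alpha}}\,d\mu_j\,d\mu_j\le\frac12\sum_{j\in I}\iint\frac{(\eta(x)-\eta(z))^2g(x)g(z)}{|x-z|^{n+\alpha}}\,d\mu_j\,d\mu_j.
\end{equation}
\item[(iii)] If $\partial_nU_1\equiv0$, then the $U_j$, $j\in I$, do not depend on $x_n$, and they satisfy \eqref{lim} in $\R^{n-1}$.
\item[(iv)] If $\int_1^\infty r^{\alpha-n}N\,dr<\infty$, then $U_j$ is $0$-homogeneous for $j\in I$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof:} (i) Let $j\in I$. Divide a fixed cube into cubes $q$ of side $r$. By Lemma \ref{bv}(ii) and (iv),
$$\sum_q\Big[\Big(\int_q|\nabla u_j^k|\Big)^2-\Big|\int_q\nabla u_j^k\Big|^2\Big]\le Cr^{n+\alpha}.$$
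Cauchy--Schwarz gives $\sum_q\big[\int_q|\nabla u_j^k|-|\int_q\nabla u^k_j|\big]\le Cr^{\alpha/2}$. Choose cubes whose faces are null for a weak limit of $|\nabla u_j^k|$. Let $k\to\infty$ and then $r\to0$. It follows that this weak limit is $\mu_j$.

By Reshetnyak's continuity theorem \cite[Theorem 2.39]{afp}, the images of $|\nabla u_j^k|\,dx$ under $x\mapsto(x,\nabla u_j^k/|\nabla u_j^k|)$ converge weakly to the image of $\mu_j$ under $x\mapsto(x,\nu_j)$. The displayed inequality now follows from \eqref{comp1}. For the last assertion take $\Phi(p)=|p|$, and $\Phi(p)=(e\cdot p)^-$ with $e$ in a countable dense set.

(ii) Use \eqref{P} with $\Phi(p)=|p|-e\cdot p$. On the left, discard the indices $j\notin I$ and use lower semicontinuity. On the right, the region $|x-z|<r$ contributes $O(r^{1-\alpha})$ by \eqref{ui}. The region $|x-z|>1/r$ contributes $O(r^{1+\alpha})$. In between, the terms with $j\notin I$ tend to zero, and the others converge by the proof of (i).

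(iii) The first statement follows from (i). Take $\eta=\zeta(x')\chi(x_n/L)$, where $\zeta$ and $\chi$ are smooth with compact support. For $t>0$,
$$(\eta(x)-\eta(z))^2\le(1+t)(\zeta(x')-\zeta(z'))^2\chi(x_n/L)^2+C_t\,\zeta(z')^2\big(\chi(x_n/L)-\chi(z_n/L)\big)^2.$$
We have $\int(\chi((a+h)/L)-\chi(a/L))^2da\le CL\min(1,h^2/L^2)$. So the last term contributes $O(L^{-\alpha})$ to \eqref{lim}. In the other terms, integration in $z_n$ produces a fixed multiple of the kernel of $\R^{n-1}$. Divide by $L$, let $L\to\infty$, and then let $t\to0$.

(iv) The functions $v_j(R_k\,\cdot)$ converge in $C^1_{loc}$ of the open half-space to the extension $V_j$ of $U_j$. For $j\in I$, the integral of $r^{\alpha-n}y^{1-\alpha}(\partial_rv_j)^2$ is scale invariant. Hence $\partial_rV_j=0$. \hfill$\Box$

\medskip
The next theorem takes the place of an improvement of flatness. It holds in every dimension and needs no information on the zeros of $H$.

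\begin{thm}\label{flat}
Suppose that some blow-down satisfies $\partial_{e_0}U_1\ge0$ and $\partial_{e_0}U_1\not\equiv0$ for some $e_0\in\R^n$. Then $u$ is one-dimensional.
\end{thm}

\noindent\textbf{Proof:} We first show that $\partial_eu_j\ge0$ in $\R^n$ for all $j$ and all $e$ close to $e_0$. After multiplying $R_k$ by a constant, we may assume $\partial_{e_0}U_1(B_{1/2})>0$. Put
$$w_j=\partial_eu_j^k,\qquad g_j=w_j^-,\qquad \tau=\sum_j\int\rho\,g_j.$$
By Lemma \ref{blow}(i) and the bound $M\le C$, we have $\limsup_k\tau\le C|e-e_0|$. So $\tau$ is as small as we wish when $e$ is close to $e_0$ and $k$ is large. The constants below do not depend on $e$, $k$ or $l$.

\emph{Step 1: every $w_j^+$ has mass.} Take $0\le\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. Then $\int\chi w_1^+\ge c$. For $j\ge2$, integrate
$$\eps^{2s_j}(-\Delta)^{s_j}w_j=\sum_ia_{ji}(R_kx)w_i$$
against $\chi$. This gives $c\int\chi w_1^+\le C\int\chi w_j^++C\tau+C\eps^\alpha$. Hence there is $c_1>0$ such that, for all $j$, all $x\in B_2$ and all small $t$ (depending on $k$),
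\begin{equation}\label{gain}
\int_{|x-z|>t}K_j\,w_j^+(z)\,dz\ge2c_1.
\end{equation}

\emph{Step 2: a recurrence.} Let $B^l=B_{1+2^{-l}}$ and $A_l=\sum_j\int_{B^l}g_j$. Suppose that $A_l\le1$ and that
\begin{equation}\label{tail}
\int_{\R^n\setminus B^l}K_j\,g_j(z)\,dz\le c_1\quad\text{for all }j\text{ and all }x\in B^{l+1}.
\end{equation}
Apply the rescaled \eqref{P} with $\Phi(p)=(e\cdot p)^-$. Then $\Xi_j(x,z)=w_j^+(z)$ wherever $g_j(x)>0$. Let $\eta$ be a standard cutoff between $B^{l+2}$ and $B^{l+1}$.

On the right side, the pairs with one point outside $B^l$ are absorbed by half of the left side, by \eqref{gain} and \eqref{tail}. For the other pairs we use \eqref{ui} when $|x-z|<r$, and a pointwise bound on the kernel otherwise. For $\eps\le r\le1$ this gives
$$\int_{B^{l+2}}g_1\le C4^lA_l\big(r^{1-\alpha}+r^{-n}A_l\big).$$

Next, $\tilde g=g1_{B^l}$ is a subsolution of the rescaled system in $B^{l+1}$. Indeed, where $g_j(x)>0$, cutting off adds at most $c_1$ to $L_j^tg_j(x)$. By \eqref{gain}, this is paid for by the term with $\Xi_j$ in \eqref{kato}. Where $g_j(x)=0$, we have $L_j^t\tilde g_j(x)\le0\le\sum_ia_{ji}g_i$. So \eqref{comp1}, with a cutoff between $B^{l+3}$ and $B^{l+2}$, gives
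$$A_{l+3}\le C\int_{B^{l+2}}g_1+C4^l\eps^\alpha A_l.$$
Choose $r=\max(\eps,A_l^{1/(2n)})$ and set $\kappa=\min(\alpha,(1-\alpha)/(2n))$. Then
\begin{equation}\label{rec}
A_{l+3}\le C4^lA_l\,(A_l^\kappa+\eps^\kappa).
\end{equation}

\emph{Step 3: iteration.} Let $\Theta=4^{2n/\kappa}$, and let $\tau_0$ be a small constant. If $\tau$ is small enough, then $\tau\le\tau_0$ and $A_i\le\tau_0\Theta^{-i}$ for $i\le2$. Suppose that this bound holds for $i\le l+2$, and that $4^l\le\eps^{-\kappa/2}$. The integral in \eqref{tail} is at most
$$C\tau+C\sum_{i<l}2^{(n+2)i}A_i\le C\tau_0\le c_1.$$
So \eqref{rec} applies. For $\tau_0$ and $\eps$ small it gives
$$A_{l+3}\le\tau_0\Theta^{-l}\,C(\tau_0^\kappa+\eps^{\kappa/2})\le\tau_0\Theta^{-l-3}.$$
The induction therefore reaches an index with $4^l>\eps^{-\kappa/2}$, and there $A_l\le\eps^n$. In the original variables, $\int_{B_{R_k}}(\partial_eu_j)^-\le R_k^{-1}$. Letting $k\to\infty$ gives $\partial_eu_j\ge0$.

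\emph{Step 4.} The closed set $\mathcal C=\{e:\partial_eU_1\ge0\}$ has $e_0$ in its interior and does not contain $-e_0$. So its boundary disconnects $\R^n$. The previous steps apply to every $e\in\mathcal C$ with $\partial_eU_1\not\equiv0$, and show that such an $e$ is interior. Thus $\partial\mathcal C$ lies in the proper subspace $\{e:\partial_eU_1\equiv0\}$. It follows that this subspace is a hyperplane and that $\mathcal C$ is a half-space. By the previous steps, $\partial_eu_j\ge0$ for all $j$ and all $e$ in the interior of $\mathcal C$. So $u$ is one-dimensional. \hfill$\Box$

\medskip
The interaction between the positive and negative parts of a derivative was exploited in \cite{sva,csv}. A De Giorgi iteration based on a stability inequality was used for minimal hypersurfaces by Bellettini \cite{bel}.

We now classify homogeneous functions in $\R^3$. The following statement does not involve the system.

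\begin{thm}\label{cone}
Let $0<\alpha<1$. Let $U\in BV_{loc}(\R^3)$ be real valued and $0$-homogeneous, with $DU=\nu\mu$, $\mu=|DU|$ and $\mu(B_r(x))\le Cr^2$. Suppose that \eqref{lim} holds with the single measure $\mu$, for all $|e|\le1$ and all $\eta\in C_c^\infty(\R^3\setminus\{0\})$. Then $\nu$ is constant $\mu$-a.e.
\end{thm}

\noindent\textbf{Proof:} \emph{Step 1: reduction to the sphere.} Write $d\mu=r\,dr\,d\bar\mu$, where $\nu\bar\mu$ is the distributional gradient of $U$ on $S^2$. Then $\nu(q)\perp q$, and caps of radius $r$ have $\bar\mu$-measure at most $Cr$. We may assume $L=\bar\mu(S^2)>0$. We choose $e=L^{-1}\int\nu\,d\bar\mu$, so that
\begin{equation}\label{g}
g(p)=\frac1L\int\Xi(p,q)\,d\bar\mu(q)\in[0,2].
\end{equation}
Let $\kappa=(1-\alpha)/2$. For $p,q\in S^2$ put $\sigma=|p-q|/2$, so that $|p-tq|^2=(1-t)^2+4t\sigma^2$. Define
$$k(\sigma)=\int_0^\infty\frac{t\,dt}{|p-tq|^{3+\alpha}},\qquad T(\sigma)=\frac12\int_0^\infty\frac{t\,(1-t^{-\kappa})^2\,dt}{|p-tq|^{3+\alpha}}.$$
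In \eqref{lim}, use $g(x)g(z)\le\frac12(g(x)^2+g(z)^2)$. Take $\eta=|x|^{-\kappa}\chi(\ell^{-1}\log|x|)$, with $\chi\in C_c^\infty(\R)$ and $\int\chi^2=1$. Since $t^{-\kappa}\log^2t\le\kappa^{-2}(1-t^{-\kappa})^2$, we have
$$\frac1\ell\int_\R\Big(\chi\big(\tfrac a\ell\big)-t^{-\kappa}\chi\big(\tfrac{a+\log t}\ell\big)\Big)^2da\le(1-t^{-\kappa})^2+C\ell^{-2}t^{-\kappa}\log^2t\le(1+C\ell^{-2})(1-t^{-\kappa})^2.$$
Dividing by $\ell$ and letting $\ell\to\infty$ gives
\begin{equation}\label{sph}
\int g(p)\int k\,\Xi(p,q)\,d\bar\mu(q)\,d\bar\mu(p)\le\int g(p)^2\int T\,d\bar\mu(q)\,d\bar\mu(p).
\end{equation}

\emph{Step 2: the kernels.} Let $k_1=k(1)=\frac1{(1+\alpha)(2+\alpha)}$. We claim that
\begin{equation}\label{ker}
k(\sigma)\ge k_1\sigma^{-2},\qquad T(\sigma)\le C\sigma^{-\alpha},\qquad J:=\frac1{k_1}\int_0^1T(\sigma)\,d\sigma\le\frac\pi2-1.
\end{equation}
Substitute $x=(t-1)/(t+1)$, and put $S=x^2+\sigma^2(1-x^2)\le1$. Then
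$$k=\int_0^1W(x)\,S^{-\frac{3+\alpha}2}dx,\qquad W(x)=\frac12\Big(\frac{1-x^2}4\Big)^\alpha\Big[\Big(\frac{1+x}2\Big)^{1-\alpha}+\Big(\frac{1-x}2\Big)^{1-\alpha}\Big].$$
The function $W$ is decreasing, and $\int_0^1W=k_1$. The variable $\xi=x/\sqrt S\ge x$ runs over $(0,1)$, and $d\xi=\sigma^2S^{-3/2}dx$. Hence $k\ge\sigma^{-2}\int_0^1W(\xi)\,d\xi$, which is the first bound.

The substitution $t=e^a$ gives
$$T=2^{-3-\alpha}\int_\R(\cosh\kappa a-1)\big(\sinh^2(a/2)+\sigma^2\big)^{-\frac{3+\alpha}2}da.$$
Use $\cosh\kappa a-1\le(1-\alpha)^2(\cosh(a/2)-1)$ and set $x=\sinh(a/2)$. Then
$$T\le\frac{(1-\alpha)^2}{2^{1+\alpha}}\int_0^\infty\Big(1-\frac1{\sqrt{1+x^2}}\Big)(x^2+\sigma^2)^{-\frac{3+\alpha}2}\,dx.$$
This gives the second bound. Next use $(x^2+\sigma^2)^{-\alpha/2}\le x^{-\alpha}$ and $\int_0^1(x^2+\sigma^2)^{-3/2}d\sigma=x^{-2}(1+x^2)^{-1/2}$. We get
$$\int_0^1T\,d\sigma\le\frac{(1-\alpha)^2}{2^{1+\alpha}}\int_0^\infty x^{-\alpha}G(x)\,dx,\qquad G(x)=\frac1{(1+x^2)(1+\sqrt{1+x^2})}.$$
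Here $G\le\frac12$ and $\int_0^\infty G=\frac\pi2-1>\frac12$. So
$$\int_0^\infty x^{-\alpha}G\,dx\le\frac\pi2-1+\frac12\int_0^1(x^{-\alpha}-1)\,dx\le\frac{\pi/2-1}{1-\alpha}.$$
Thus $J\le(\frac\pi2-1)(1-\alpha^2)(1+\frac\alpha2)2^{-\alpha}\le\frac\pi2-1$, which proves \eqref{ker}. In particular the right side of \eqref{sph} is finite.

\emph{Step 3: a divergence-free field.} The function $f=T/k_1$ is decreasing. So
$$h(\sigma)=\frac1\sigma\int_0^\sigma f-J$$
is decreasing, and
\begin{equation}\label{h}
0\le h\le J(\sigma^{-1}-1),\qquad f-J\le h\le C\sigma^{-\alpha}.
\end{equation}
Fix $p$ with $\nu(p)\perp p$. Take polar coordinates $(\theta,\varphi)$ centered at $p$, with $\varphi=0$ in the direction $\nu(p)$. Then $\sigma=\sin(\theta/2)$. Put $\psi(\theta)=h\sin\theta$ and
$$Y=h\cos\varphi\;e_\theta-\psi'\sin\varphi\;e_\varphi.$$
This is the rotated gradient of $\psi\sin\varphi$, a function that is smooth on $S^2\setminus\{p\}$. Hence
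$$\int Y\cdot\nu\,d\bar\mu=0.$$
To justify this at $p$, cut off $\psi\sin\varphi$ at distance $r$ from $p$. The error is $O(r^{1-\alpha})$.

The part of $\nu(p)$ tangent to $S^2$ at $q$ is $\nu^\top=\cos\theta\cos\varphi\,e_\theta-\sin\varphi\,e_\varphi$. So
$$h\nu^\top-Y=-h(1-\cos\theta)\cos\varphi\;e_\theta-(h-\psi')\sin\varphi\;e_\varphi.$$
As $h$ is decreasing, $h-\psi'\ge h(1-\cos\theta)\ge0$. Therefore $|h\nu^\top-Y|\le h-\psi'$. Taking the scalar product with $\nu(q)$ gives $\psi'\le h\,\Xi(p,q)+Y\cdot\nu(q)$. Hence
\begin{equation}\label{cal}
\int\psi'\,d\bar\mu\le\int h\,\Xi(p,q)\,d\bar\mu(q).
\end{equation}

\emph{Step 4: conclusion.} Since $\sigma\,dh/d\sigma=f-J-h$, we have $\psi'=(1-\sigma^2)(f-J)-\sigma^2h$. By \eqref{h},
$$f=\psi'+J+\sigma^2(f-J+h)\le\psi'+J+2J\sigma(1-\sigma)\le\psi'+\tfrac32J.$$
Integrate this, multiply by $g(p)$, and use \eqref{cal} and \eqref{g}. Since $2h\le J(\sigma^{-2}-1)$, we obtain
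$$g(p)\int f\,d\bar\mu\le\int\big(\tfrac32J+2h\big)\,\Xi(p,q)\,d\bar\mu(q)\le\tfrac32J\int\sigma^{-2}\,\Xi(p,q)\,d\bar\mu(q).$$
By \eqref{ker}, this implies $g(p)\int T\,d\bar\mu\le\frac32J\int k\,\Xi\,d\bar\mu$ for $\bar\mu$-a.e.\ $p$. Moreover
$$\tfrac32J\le\tfrac{3\pi}4-\tfrac32<1.$$
So the left side of \eqref{sph}, which is finite, must vanish. As $\int k\,\Xi\,d\bar\mu\ge k_1Lg(p)$, we get $g=0$ a.e. By \eqref{g}, $\nu$ is constant. \hfill$\Box$

\medskip
The weight $|x|^{-\kappa}$ and the reduction to the sphere are standard for cones, see \cite{ddw,ccs1,ts}. The kernels $k$ and $T$ appear in \cite{ts}, where cones with almost constant normal are shown to be flat. Test functions that measure the tilt of the normal go back to Schoen and Simon \cite{ss}. The choice \eqref{g} and the inequality \eqref{cal} are what allow us to treat every $\alpha$ without a smallness assumption.

\section{Symmetry Results; General Nonlinearity}\label{s5}

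If $u$ is $H$-monotone in $\R^n$, its limits $u^{\pm\infty}$ are bounded stable solutions in $\R^{n-1}$. Stability in the lower dimension follows by testing $Q$ with $\xi(x')\chi(x_n/L)$ and letting $L\to\infty$.

\begin{thm}\label{thA}
Assume \eqref{coupled} and $s_*<1/2$. Then every bounded $H$-monotone solution of \eqref{main} in $\R^3$ is one-dimensional.
\end{thm}

\noindent\textbf{Proof:} By Lemma \ref{bv}(v), $u^{\pm\infty}$ are one-dimensional. Lemma \ref{slide} then gives \eqref{sign}, so Theorem \ref{mono} applies. In case (b) we have $D(R)=o(R^2)$, and Lemma \ref{bv}(v) concludes the proof.

In case (a), Lemma \ref{blow}(i) gives a blow-down with $U_1$ nonconstant. We have $\partial_3U_1\ge0$. If $\partial_3U_1\not\equiv0$, apply Theorem \ref{flat}. Otherwise \eqref{lim} holds in $\R^2$, by Lemma \ref{blow}(iii). Take $e=0$, and let $\eta$ be a standard cutoff at scale $R$. The right side of \eqref{lim} is $O(R^{-\alpha})$. So $\nu$ is constant, and Theorem \ref{flat} applies with $e_0=\nu$. \hfill$\Box$

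\begin{thm}\label{thB}
Assume \eqref{coupled}, $s_*<1/2$, {\rm(A1)} and {\rm(A2)}. Let $u$ be a bounded solution of \eqref{main}. Suppose that either $n=3$ and $u$ is stable, or $n=4$ and $u$ is $H$-monotone. Then $u$ is one-dimensional.
\end{thm}

\noindent\textbf{Proof:} We first note that, by (A2), inequality \eqref{lim} for a blow-down with $\mu_1\ne0$ reduces to the same inequality for the single measure $\mu_1$. This is clear if $I=\{1\}$. In the other case $\mathcal Z$ has at most two points, and by \eqref{V} the map $U$ takes its values in $\mathcal Z$ a.e. Then each $\mu_j$ is a constant multiple of $\mu_1$.

Let $n=3$. By (A1), either \eqref{sign} holds or $n<10s_*$. So Theorem \ref{mono} applies. In case (b) we conclude by Lemma \ref{bv}(v). In case (a), Lemma \ref{blow} gives a blow-down for which $U_1$ is nonconstant, is $0$-homogeneous and satisfies \eqref{lim}. By Theorem \ref{cone}, $\nu$ is constant. Theorem \ref{flat} with $e_0=\nu$ shows that $u$ is one-dimensional.

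Let $n=4$. By the case just proved, $u^{\pm\infty}$ are one-dimensional. Lemma \ref{slide} gives \eqref{sign}, so Theorem \ref{mono} applies again.

Case (b) cannot occur. Indeed, by $(M_\beta)$ and Poincar\'e's inequality, the averages of $u$ over $B_R(x)$ and $B_{2R}(x)$ would differ by at most $CR^{-\beta}$. They would then converge, uniformly in $x$, to a limit independent of $x$. So $\mathcal Z$ would have only one point, contrary to Lemma \ref{slide}.

Hence there is a blow-down with $U_1$ nonconstant and $0$-homogeneous. If $\partial_4U_1\not\equiv0$, apply Theorem \ref{flat}. Otherwise Lemma \ref{blow}(iii) and Theorem \ref{cone} show that $\nu$ is constant, and Theorem \ref{flat} applies with $e_0=\nu$. \hfill$\Box$

\medskip
In terms of the original unknowns, both theorems give $v_i(x,y)=v_i^*(\Gamma\cdot x,y)$ with a common $\Gamma$. The gradients $\nabla u_i$ and $\nabla u_j$ point in the same direction if $\partial_jH_i>0$, and in opposite directions if $\partial_jH_i<0$. This is the conclusion of \cite[Theorem 4.2]{faz}.

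\section{Allen--Cahn Equations and Minimal Cones; Particular Cases}\label{s6}

\begin{cor}
Bounded stable solutions in $\R^3$ and bounded monotone solutions in $\R^4$ are one-dimensional in each of the following cases:
\begin{enumerate}
\item[(i)] $m=1$, $0<s<1/2$, and all zeros of $H$ are simple, for instance $H(u)=u-u^3$ or $H(u)=\sin u$;
\item[(ii)] $m=1$, $3/10<s<1/2$, and $H$ is arbitrary;
\item[(iii)] $m=2$, $s_*<1/2$, and $H_i(u)=u_i-u_i^3+\lambda(u_{3-i}-u_i)$ with $\lambda\ge1/2$.
\end{enumerate}
\end{cor}

\noindent\textbf{Proof:} Conditions (A1) and (A2) are immediate in (i) and (ii). In (iii), subtracting the two equations $H_i=0$ gives $u_1=u_2$. So the zeros of $H$ are $0$, which is unstable, and $\pm(1,1)$, which minimize $F$. Apply Theorem \ref{thB}. \hfill$\Box$

\medskip
Finally, let $0<\alpha<1$, and let $E\subset\R^3$ be a nontrivial cone whose boundary $\Sigma$ is smooth away from the origin. Let $\nu$ be its inner normal and $\mu=\mathcal H^2|_\Sigma$. The cone is $\alpha$-minimal if
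$$\mathrm{P.V.}\int(1_{E^c}-1_E)(z)\,|x-z|^{-3-\alpha}dz=0\quad\text{for all }x\in\Sigma\setminus\{0\}.$$
Its Jacobi operator is \cite{ddw,ffmmm}
$$\mathcal J\xi(x)=\mathrm{P.V.}\int\frac{\xi(x)-\xi(z)}{|x-z|^{3+\alpha}}\,d\mu(z)-c(x)\xi(x),\qquad c(x)=\int\frac{1-\nu(x)\cdot\nu(z)}{|x-z|^{3+\alpha}}\,d\mu(z).$$
The cone is stable if $\int\xi\,\mathcal J\xi\,d\mu\ge0$ for all $\xi\in C_c^\infty(\Sigma\setminus\{0\})$.

\begin{thm}\label{thC}
For every $\alpha\in(0,1)$, every stable $\alpha$-minimal cone in $\R^3$ that is smooth away from the origin is a half-space.
\end{thm}

\noindent\textbf{Proof:} By translation invariance of the equation, $\mathcal J(e\cdot\nu)=0$ for every $e$; see \cite{ddw,ts}. So $g=1-e\cdot\nu$ satisfies $\mathcal Jg=-c$. For $\eta\in C_c^\infty(\R^3\setminus\{0\})$, the identity used in Lemma \ref{poin} gives
$$0\le\int\eta g\,\mathcal J(\eta g)\,d\mu=-\int\eta^2g\,c\,d\mu+\frac12\iint\frac{(\eta(x)-\eta(z))^2g(x)g(z)}{|x-z|^{3+\alpha}}\,d\mu\,d\mu.$$
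This is \eqref{lim} for $U=1_E$. By Theorem \ref{cone}, $\nu$ is constant. \hfill$\Box$

\begin{cor}
Let $0<\alpha<1$. Minimizers of the $\alpha$-perimeter have smooth boundary in $\R^3$. In $\R^n$ with $n\ge4$, their singular set has Hausdorff dimension at most $n-4$. Entire $\alpha$-minimal graphs in $\R^4$ are hyperplanes.
\end{cor}

\noindent\textbf{Proof:} Minimizing cones in $\R^2$ are flat \cite{sva}. So, by \cite{crs,bfv}, a minimizing cone in $\R^3$ is smooth away from the origin. It is stable, hence flat by Theorem \ref{thC}. The first two assertions follow from the dimension reduction in \cite{crs} and the higher regularity in \cite{bfv}. The last one follows from \cite{fv}, where it is shown that entire $\alpha$-minimal graphs in $\R^{n+1}$ are flat if there is no singular minimizing cone in $\R^n$. \hfill$\Box$

\end{document}
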